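\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\Cl}{\on{Cl}}
\newcommand{\dv}{\on{div}}

\title{$\bA^1$-connectedness of log Fano varieties}
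\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a complex dlt Fano pair, and let $U$ be the smooth locus of $X\setminus\lfloor\Delta\rfloor$. We prove that two general points of $U$ lie on the image of a morphism $\bA^1\to U$ if and only if $U$ has no nonconstant invertible functions. Without the latter assumption, we connect general points on a general fiber of the quasi-Albanese map, and we show that all logarithmic tensors are generated by logarithmic derivatives of units. For smooth pairs this answers questions of Campana--P\u{a}un and of Chen--Lehmann--Tanimoto. The proof uses the equations of the boundary in the Cox ring to degenerate a torsor over $U$ to a klt cone, and then deforms complete rational curves coming from that cone into affine lines.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Rational curves on Fano varieties}
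We work over $\bC$. Campana \cite{Cam92} and Koll\'ar, Miyaoka and Mori \cite{KMM92} proved that a smooth Fano variety is rationally connected. For a Fano variety with klt singularities one asks for rational curves that stay in the smooth locus. Keel and McKernan \cite{KMc99} constructed such curves on surfaces. In arbitrary dimension their existence was established very recently by Xu \cite{Xu26} and by Chen and Tseng \cite{CT26b}. Rational curves with prescribed finite tangency along a boundary divisor, as predicted by Campana for klt Fano orbifolds, are constructed in \cite{CT26a,CT26b}; see also \cite{LT26}.

\subsection{Affine lines on log Fano varieties}
Let $X$ be a smooth projective variety, let $D$ be a reduced simple normal crossings divisor with $-(K_X+D)$ ample, and let $U=X\setminus D$. The role of rational curves is now played by morphisms $\bA^1\to U$. We call $U$ \emph{$\bA^1$-connected} if two general points lie on the image of such a morphism. The literal analogue of the theorem of \cite{Cam92,KMM92} is false, because an invertible function is constant on every affine line. For example, the complement of two lines in $\bP^2$ is $\bA^1\times\bG_m$.

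The problem is whether invertible functions are the only obstruction. Chen, Lehmann and Tanimoto raise it in \cite[\S3]{CLT26}. They show that there are further obstructions when $-(K_X+D)$ is only nef and big, and they leave the ample case open. A cohomological form of the problem was posed earlier by Campana and P\u{a}un \cite[\S2.4]{CP19}: if a log Fano pair has no logarithmic $1$-forms, must all of its logarithmic tensors vanish?

The closest earlier results are the following. Zhu \cite{Zhu16} characterized $\bA^1$-connected surfaces by the vanishing of logarithmic tensors, building on \cite{KMc99}. Chen and Zhu \cite{CZ19} gave a sufficient condition in every dimension, in terms of free rational curves inside a boundary stratum that have suitable intersection numbers with the components of $D$. It applies, for instance, to a log Fano pair whose boundary is smooth, irreducible and ample. Jovinelly, Lehmann and Riedl \cite[\S1.3]{JLR25} proved that a $\bQ$-factorial lc Fano pair without logarithmic tensors carries very free logarithmic curves, with no control on the genus or the number of punctures. They expect such a pair to be $\bA^1$-connected.

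\subsection{Main results}\label{sec: main results}
We solve the problem in every dimension, for all dlt Fano pairs. Throughout the paper, $(X,\Delta)$ is a projective dlt pair of dimension $n\geq 1$, with $\Delta$ an effective $\bQ$-divisor and $-(K_X+\Delta)$ ample. Write
\[
D=\lfloor\Delta\rfloor=D_1+\dots+D_k,\qquad U=X_{\reg}\setminus D .
\]
Let $X^\circ\supseteq U$ be the largest open subset of $X_{\reg}$ on which $D$ has simple normal crossings. Its complement in $X$ has codimension at least two.

An \emph{$\bA^1$-curve} is a nonconstant morphism $f\colon\bP^1\to X^\circ$ with $f^{-1}(D)\subseteq\{\infty\}$. It is \emph{very free} if $f^*T_X(-\log D)$ is ample.

\begin{thm}\label{thm: intro main}
The following are equivalent.
\begin{enumerate}[\rm(a)]
\item Every invertible regular function on $U$ is constant.
\item $U$ is $\bA^1$-connected.
\item $H^0\bigl(X^\circ,\Omega^1_X(\log D)^{\otimes r}\bigr)=0$ for all $r>0$.
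\end{enumerate}
If these conditions hold, then any finite number of general points of $U$ lie on a very free $\bA^1$-curve.
\end{thm}

Taking divisors identifies the group of units modulo constants with the group of relations among the boundary components:
\begin{equation}\label{eqn: units}
M:=\cO(U)^\times/\bC^\times\cong\ker\bigl(\bZ^k\to\Cl(X)\bigr).
\end{equation}
Thus (a) says that $D_1,\dots,D_k$ are linearly independent in $\Cl(X)\otimes\bQ$. In particular, it holds whenever $D$ is irreducible, whatever the normal bundle of $D$ may be.

Let $q$ be the rank of $M$, let $u_1,\dots,u_q$ be units forming a basis of $M$, and let
\[
\alpha=(u_1,\dots,u_q)\colon U\longrightarrow\bG_m^q
\]
be the quasi-Albanese map. Theorem~\ref{thm: intro main} is deduced from the next two statements, which hold for every $q$. They are proved in Theorem~\ref{thm: main} and in Section~\ref{sec: tensors}.

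\begin{thm}\label{thm: intro albanese}
The map $\alpha$ is dominant, and its nonempty fibers are irreducible. Any finite number of general points on a general fiber lie on an $\bA^1$-curve $f$ with
\[
f^*T_X(-\log D)\cong\cO_{\bP^1}^{\oplus q}\oplus\cE,\qquad \cE\text{ ample}.
\]
The numerical class of $f$ can be taken on any prescribed rational ray of classes that are positive on all nonzero effective divisors.
\end{thm}

\begin{thm}\label{thm: intro tensors}
For every $r>0$, the map $u\mapsto du/u$ induces an isomorphism
\[
(M\otimes\bC)^{\otimes r}\xrightarrow{\ \sim\ }H^0\bigl(X^\circ,\Omega^1_X(\log D)^{\otimes r}\bigr).
\]
\end{thm}

Theorem~\ref{thm: intro tensors} answers the question of Campana and P\u{a}un affirmatively. Theorem~\ref{thm: intro main} answers the question in \cite{CLT26}, and it confirms the expectation of \cite{JLR25} for dlt pairs. We do not treat general lc pairs, for which (a) does not imply (b); see Remark~\ref{rem: sharp}.

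By \cite[Theorem~5.3]{ADGWX26}, the complement of a simple normal crossings divisor in a projective manifold is an Oka manifold as soon as there is a very free $\bA^1$-curve. This gives the following consequence.

\begin{cor}
Let $X$ be a projective manifold and $D$ a reduced simple normal crossings divisor with $-(K_X+D)$ ample. If the components of $D$ are linearly independent in $\on{Pic}(X)\otimes\bQ$, then $X\setminus D$ is an Oka manifold.
\end{cor}

The proof takes place on the spectrum $W$ of the Cox ring of $X$, where each $D_j$ has a global equation $x_j$. These equations define a morphism $x\colon W\to\bA^k$. When $q=0$, a general fiber of $x$ agrees in codimension one with a torsor over $U$. The main geometric step, proved in Proposition~\ref{prop: central fiber}, describes the central fiber.

\begin{prop}\label{prop: intro cone}
The morphism $x$ is flat, and $V=x^{-1}(0)$ is an irreducible normal cone with Gorenstein klt singularities.
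\end{prop}

We apply the theorem of \cite{Xu26,CT26b}, recalled as Theorem~\ref{thm: smooth locus}, to a projective closure of $V$. The result is a homogeneous solution of $x_1=\dots=x_k=0$ in two variables $y_0,y_1$. We deform it to a solution of
\[
x_j=c_j\,y_0^{d_j},\qquad c_j\neq0,\quad j=1,\dots,k .
\]
The corresponding curve in $X$ meets the boundary only at $y_0=0$.

The idea of obtaining affine lines by deforming complete curves out of the boundary is due to Keel--McKernan and Chen--Zhu \cite{KMc99,CZ19}. The gain from working in $W$ is that $V$ is larger than the torsor over the stratum $D_1\cap\dots\cap D_k$. It supplies enough curves even when that stratum is a point or has negative normal bundle. Our analysis of the singularities of $W$ is in the spirit of \cite{GOST15,KO15}, and the family $x$ is a deformation of negative weight in the sense of Pinkham \cite{Pin74}. A reduction to the smooth locus of an auxiliary Fano variety was used for finite multiplicities in \cite{LT26}.

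\subsection{Organization of the paper}
Section~\ref{sec: prelim} collects what we need about pairs, rational curves and Cox rings. In Section~\ref{sec: central fiber} we prove Proposition~\ref{prop: intro cone}. In Section~\ref{sec: cones} we construct homogeneous maps to klt cones and deform them to nearby fibers; this section does not refer to $X$. In Section~\ref{sec: affine lines} we descend these maps to $X$ and prove the three theorems above.

\section{Log Fano pairs and their Cox rings}\label{sec: prelim}

\subsection{Singularities of pairs and rational curves}
We use the terminology of \cite{KM98}. The discrepancy of a prime divisor $E$ over $Y$ with respect to a pair $(Y,B)$ is denoted by $a(E;Y,B)$. An open subset of a variety is \emph{big} if its complement has codimension at least two. We need the following standard facts.
\begin{enumerate}[(F1)]
\item Let $Y'\to Y$ be a finite surjective morphism of normal varieties that is \'etale in codimension one. A pair on $Y$ is klt (resp.\ lc) if and only if its pullback to $Y'$ is \cite[Proposition~5.20]{KM98}.
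\item A klt variety has rational singularities, and so it is Cohen--Macaulay. Gorenstein rational singularities are klt \cite[Theorem~5.22 and Corollary~5.24]{KM98}.
\item If $(Y,S)$ is plt with $S$ reduced, then $S$ is normal \cite[Proposition~5.51]{KM98}.
\item If $(Y,S+B)$ is lc, $S$ is a normal Cartier divisor and $B$ is effective and $\bQ$-Cartier, then $(S,B|_S)$ is lc \cite[Proposition~5.46]{KM98}.
\end{enumerate}

The only recent input to the proofs of our theorems is the following result.

\begin{thm}[{\cite[\S1]{Xu26}, \cite[Corollary~6.2]{CT26b}}]\label{thm: smooth locus}
Let $P$ be a projective klt variety of positive dimension with $-K_P$ ample. There is a morphism $g\colon\bP^1\to P_{\reg}$ such that $g^*T_P$ is ample.
\end{thm}

A general deformation of $g$ has its image in any given big open subset of $P$, by \cite[Proposition~II.3.7]{Kol96}.

\subsection{The total coordinate space}\label{sec: cox}
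By \cite[Proposition~2.43]{KM98}, we can perturb $\Delta$ to a klt boundary $\Delta'$ with $-(K_X+\Delta')$ ample. Hence a resolution of $X$ has vanishing irregularity, and $\Cl(X)$ is finitely generated. The Cox ring
\[
R=\bigoplus_{[L]\in\Cl(X)}H^0\bigl(X,\cO_X(L)\bigr)
\]
is finitely generated, by \cite[Corollary~1.3.2]{BCHM10} applied to a small $\bQ$-factorialization of $X$. Put
\[
W=\on{Spec}R,\qquad H=\on{Hom}(\Cl(X),\bG_m).
\]
We recall the basic properties of $W$ from \cite[\S\S1.5--1.6]{ADHL15}. It is an irreducible normal variety with an action of $H$. It has a big invariant open subset $W^\circ$ which is an $H$-torsor
\[
\pi\colon W^\circ\longrightarrow X^\circ .
\]
Local sections of $\cO_X(L)$ on $X^\circ$ are the functions on the torsor that are homogeneous of degree $[L]$.

For a $\bQ$-divisor $B$ on $X$, let $\widehat B$ be the closure in $W$ of $\pi^*(B|_{X^\circ})$. If $B$ is the divisor of a section $s\in H^0(X,\cO_X(L))$, then $\widehat B$ is the divisor of the function $s\in R$. Therefore $\widehat B$ is principal whenever $B$ is integral. Since $\Omega^1_{W^\circ/X^\circ}$ is trivial, we also get $K_W\sim\widehat{K_X}\sim0$. We fix $x_j\in R$ of degree $[D_j]$ with $\dv(x_j)=\widehat{D_j}$.

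\begin{defn}
A \emph{cone} is an irreducible affine variety whose coordinate ring is graded by $\bZ_{\geq0}$, with degree zero part $\bC$. A \emph{positive class} on $X$ is a homomorphism $\beta\colon\Cl(X)\to\bZ$ that is positive on every nonzero effective divisor.
\end{defn}

In a cone, every irreducible component of a closed $\bG_m$-invariant subset contains the vertex. Positive classes exist: the degree with respect to a very ample divisor is one. A positive class $\beta$ is a nontrivial one-parameter subgroup $\bG_m\to H$, and it makes $W$ a cone. We fix $\beta$ from now on. Then $x_j$ has weight $w_j=\beta(D_j)>0$.

\subsection{Log canonical pairs on the total coordinate space}
The following lemma is a version for pairs of one implication in \cite{KO15}. We include a proof.

\begin{lemma}\label{lem: lc}
Let $B$ be an effective $\bQ$-divisor on $X$ such that $(X,B)$ is lc and $K_X+B\sim_{\bQ}0$. Then $(W,\widehat B)$ is lc.
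\end{lemma}

\begin{proof}
Let $H^0\cong\bG_m^\rho$ be the identity component of $H$. The quotient $X_1^\circ=W^\circ/H^0$ is a connected finite \'etale cover of $X^\circ$. Let $X_1$ be the normalization of $X$ in this cover, and let $B_1$ be the pullback of $B$. By (F1) the pair $(X_1,B_1)$ is lc. Choose $r>0$ and a rational $r$-canonical form $\omega$ on $X_1$ with divisor $-rB_1$.

The $H^0$-torsor $W^\circ\to X_1^\circ$ is Zariski locally trivial. In a local trivialization with fiber coordinates $t_1,\dots,t_\rho$, set
\[
\widehat\omega=\omega\otimes\Bigl(\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_\rho}{t_\rho}\Bigr)^{\otimes r}.
\]
A change of trivialization multiplies each $t_i$ by a function on the base. This does not change $\widehat\omega$, since $\omega$ is a pluriform of top degree on the base. Hence $\widehat\omega$ is a rational $r$-canonical form on $W$. Its divisor is $-r\widehat B$, because this holds on the big open subset $W^\circ$.

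One trivialization gives a birational map from $W$ to the projective variety $Y=X_1\times(\bP^1)^\rho$. On $Y$, the divisor of $\widehat\omega$ is $-rB_Y$, where $B_Y$ is the sum of the pullbacks of $B_1$ and of the toric boundary. The pair $(Y,B_Y)$ is lc, as one sees by taking the product of a log resolution of $(X_1,B_1)$ with $(\bP^1)^\rho$. Every prime divisor $E$ over $W$ is also a divisor over $Y$, and
\[
a(E;W,\widehat B)=\tfrac1r\on{ord}_E(\widehat\omega)=a(E;Y,B_Y)\geq-1 .\qedhere
\]
\end{proof}

\section{The cone cut out by the boundary equations}\label{sec: central fiber}

In this section we study the morphism $x=(x_1,\dots,x_k)\colon W\to\bA^k$. On $W^\circ$ the divisors $\widehat{D_j}$ are smooth and meet transversally, so the issue is their behavior on $W\setminus W^\circ$. The next lemma controls this set. It is here that ampleness and the dlt condition are used together.

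\begin{lemma}\label{lem: s}
There are a nonzero homogeneous element $s\in R$ and a rational number $\epsilon>0$ such that $W_s:=\{s\neq0\}$ is contained in $W^\circ$ and the pair
\[
\bigl(W,\ \dv(x_1\cdots x_k)+\epsilon\dv(s)\bigr)
\]
is lc.
\end{lemma}

\begin{proof}
Put $A=-(K_X+\Delta)$. As $(X,\Delta)$ is dlt, it has finitely many lc centers, and each of them meets $X^\circ$. For $r$ large and divisible we can therefore choose a nonzero section $s\in H^0(X,\cO_X(rA))$ which vanishes on $X\setminus X^\circ$ and whose divisor $G$ contains no lc center.

The open set $X\setminus G$ is affine and lies in $X^\circ$. Hence $\pi^{-1}(X\setminus G)=W_s\cap W^\circ$ is affine. It is a big open subset of the normal affine variety $W_s$, so it equals $W_s$.

Since $G$ contains no lc center, $(X,\Delta+\epsilon G)$ is lc for a sufficiently small rational $\epsilon\in(0,1/r)$. By Bertini's theorem there is an effective $\bQ$-divisor $G'\sim_{\bQ}(1-r\epsilon)A$ such that $(X,B)$ is lc for $B=\Delta+\epsilon G+G'$. We have $K_X+B\sim_{\bQ}0$, so $(W,\widehat B)$ is lc by Lemma~\ref{lem: lc}. The divisor $\widehat B-\widehat D-\epsilon\widehat G$ is effective and $\bQ$-Cartier. Removing it preserves log canonicity.
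\end{proof}

\begin{prop}\label{prop: central fiber}
The sequence $x_1,\dots,x_k$ is regular in $R$, and $x$ is flat. The scheme $V=x^{-1}(0)$ is a normal cone of positive dimension with Gorenstein klt singularities, and it meets $W^\circ$.
\end{prop}

\begin{proof}
Take $s$ and $\epsilon$ as in Lemma~\ref{lem: s}. For $0\leq j\leq k$, let $V_j\subseteq W$ be the subscheme defined by $x_1,\dots,x_j$. Since $W_s\subseteq W^\circ$, the scheme $V_j\cap W_s$ is smooth, and $x_{j+1},\dots,x_k$ cut out smooth transversal divisors on it. We prove the following by induction on $j$.
\begin{quote}
$(*_j)$ The scheme $V_j$ is an irreducible normal variety that meets $W_s$, the divisor $K_{V_j}$ is Cartier, and $\bigl(V_j,\dv(x_{j+1}\cdots x_k)+\epsilon\dv(s)\bigr)$ is lc.
\end{quote}
The case $j=0$ follows from Section~\ref{sec: cox} and Lemma~\ref{lem: s}.

Assume $(*_j)$. If $E$ is a prime divisor over $V_j$ with center contained in $\{s=0\}$, then
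\begin{equation}\label{eqn: strict}
a\bigl(E;V_j,\dv(x_{j+1}\cdots x_k)\bigr)\geq-1+\epsilon\on{ord}_E(s)>-1 .
\end{equation}
As $V_j\cap W_s$ is smooth, it follows that $V_j$ is klt. By (F2) it is Cohen--Macaulay, and hence Gorenstein.

Suppose that $j<k$. The subscheme $V_{j+1}\subset V_j$ is an effective Cartier divisor, and it is nonempty because it contains the vertex. By \eqref{eqn: strict}, none of its components lies in $\{s=0\}$. It is therefore generically reduced. Being Cohen--Macaulay, it is reduced. Inequality \eqref{eqn: strict} and the smoothness of $V_{j+1}\cap W_s$ show that $(V_j,V_{j+1})$ is plt. Thus $V_{j+1}$ is normal by (F3). All its irreducible components contain the vertex, so it is irreducible. By adjunction $K_{V_{j+1}}$ is Cartier, and (F4) gives the last assertion of $(*_{j+1})$.

We conclude that the sequence is regular, and that $V=V_k$ is a normal Gorenstein klt cone meeting $W^\circ$. The $\bG_m$-orbits in $W^\circ$ are one-dimensional, so $\dim V>0$. Finally, a positively graded ring is free over the subalgebra generated by a homogeneous regular sequence. Hence $x$ is flat.
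\end{proof}

\begin{remark}
Although $W^\circ$ is big in $W$, the set $V\cap W^\circ$ need not be big in $V$. Let $X$ be a Hirzebruch surface, and let $D$ be the sum of a fiber and a section of minimal self-intersection. Then $W=\bA^4$ and $V=\bA^2$, whereas $V\cap W^\circ=\bG_m^2$ is the fiber of $\pi$ over the node of $D$. The maps to $V$ constructed below may leave $W^\circ$. Only their general deformations will be used to define curves in $X$.
\end{remark}

\section{Homogeneous maps to cones}\label{sec: cones}

Let $y_0,y_1$ be coordinates on $\bA^2$. We write $\infty=[0:1]\in\bP^1$, and we identify $t\in\bA^1$ with $[1:t]$.

\begin{defn}
Let $Z$ be a variety with a $\bG_m$-action and let $m>0$. A \emph{homogeneous map of degree $m$} is a morphism $\gamma\colon\bA^2\setminus\{0\}\to Z$ with $\gamma(\lambda y)=\lambda^m\cdot\gamma(y)$. If $\cF$ is an equivariant vector bundle on $Z$, then $\gamma^*\cF$ descends to a vector bundle on $\bP^1$, which we denote by $\cF_\gamma$.
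\end{defn}

If $\gamma$ is the identity of $\bA^2\setminus\{0\}$, then $(T_Z)_\gamma=\cO(1)^{\oplus2}$. If $Z=\bA^1$ with a coordinate of weight one, then $(T_Z)_\gamma=\cO(m)$. Precomposing $\gamma$ with $(y_0,y_1)\mapsto(y_0^e,y_1^e)$ multiplies by $e$ both $m$ and the degrees of all line bundle summands of $\cF_\gamma$.

\subsection{Maps to a klt cone}

\begin{prop}\label{prop: maps to cone}
Let $V$ be a normal cone of positive dimension with Gorenstein klt singularities. There is a homogeneous map $\gamma\colon\bA^2\setminus\{0\}\to V_{\reg}$ such that $(T_V)_\gamma$ is ample.
\end{prop}

\begin{proof}
Write $V=\on{Spec}S$, and let $e$ be the greatest common divisor of the degrees occurring in $S$. A homogeneous map for the grading divided by $e$ becomes homogeneous for the original grading after precomposition with $(y_0^e,y_1^e)$. We may thus assume that $e=1$.

Adjoin a variable $z$ of degree one, and set
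\[
C=\on{Spec}S[z]=V\times\bA^1,\qquad P=\on{Proj}S[z].
\]
Let $C^\circ\subseteq V_{\reg}\times\bA^1$ be the open set of points with trivial stabilizer. The stabilizer is trivial wherever $z\neq0$. Since $e=1$, it is also trivial at a general point of $\{z=0\}$. Hence $C^\circ$ is big in $C$. It is a $\bG_m$-torsor over a smooth big open subset $P^\circ\subseteq P$.

We claim that $P$ is klt and that $-K_P$ is ample. Let $h\in S[z]$ be nonzero and homogeneous of degree $d>0$. The action map $\bG_m\times\{h=1\}\to\{h\neq0\}$ is finite \'etale, so $\{h=1\}$ is klt. The corresponding affine chart of $P$ is $\{h=1\}/\mu_d$, and the quotient map is \'etale in codimension one. By (F1), $P$ is klt. The graded ring $S[z]$ is Gorenstein, so its canonical module has a homogeneous generator $\omega$. This ring has rational singularities, so its $a$-invariant is negative \cite{Fle81,Wat83}. In other words, $\omega$ has weight $b>0$. Contracting $z^{-b}\omega$ with the vector field of the action gives a rational top form on $P$ with divisor $-bP_\infty$, where $P_\infty=\{z=0\}$. The divisor $P_\infty$ is $\bQ$-Cartier and ample, which proves the claim.

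By Theorem~\ref{thm: smooth locus} there is a morphism $g\colon\bP^1\to P^\circ$ with $g^*T_P$ ample. Let $m=\deg g^*P_\infty>0$. The pullback of the torsor $C^\circ$ under $g$ is the complement of the zero section in $\cO(-m)$. Therefore $g$ lifts to a homogeneous map
\[
\widetilde g=(\gamma,\zeta)\colon\bA^2\setminus\{0\}\longrightarrow C^\circ\subseteq V_{\reg}\times\bA^1
\]
of degree $m$. The bundle $\cM=(T_C)_{\widetilde g}=(T_V)_\gamma\oplus\cO(m)$ sits in an exact sequence
\[
0\longrightarrow\cO\xrightarrow{\ \xi\ }\cM\longrightarrow g^*T_P\longrightarrow0,
\]
where $\xi$ is the vector field of the action.

Let $\varphi\colon\cM\to\cO$ be a homomorphism. The differential of $\widetilde g$ is a map $\cO(1)^{\oplus2}\to\cM$ that sends the Euler vector field to $m\xi$. Its composite with $\varphi$ vanishes, so $\varphi(\xi)=0$. Thus $\varphi$ factors through the ample bundle $g^*T_P$, and $\varphi=0$. A vector bundle on $\bP^1$ with no nonzero map to $\cO$ is ample. Hence $\cM$ is ample, and so is its summand $(T_V)_\gamma$.
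\end{proof}

\subsection{Deformation to the nearby fibers}\label{sec: deformation}
In this subsection $W=\on{Spec}R$ is an arbitrary cone, and $x_1,\dots,x_k\in R$ is a regular sequence of homogeneous elements of weights $w_1,\dots,w_k>0$. Let $x\colon W\to\bA^k$ be the resulting flat morphism, with fibers $W_c$. We assume that $V=W_0$ is a normal cone of positive dimension with Gorenstein klt singularities. Let $W^{\sm}$ be the open set on which $x$ is smooth, and let $T_x$ be the relative tangent bundle on $W^{\sm}$. By flatness, $W^{\sm}\cap V=V_{\reg}$.

\begin{lemma}\label{lem: fibers}
Every fiber $W_c$ is irreducible, and $W^{\sm}$ is big in $W$.
\end{lemma}

\begin{proof}
Choose a homogeneous basis of $R$ over $\bC[x_1,\dots,x_k]$. It maps to a basis of $\cO(W_c)$, and the image of $R_{\leq d}$ is spanned by the basis elements of degree at most $d$. The associated graded ring of this filtration of $\cO(W_c)$ is therefore the domain $\cO(V)$. Hence $\cO(W_c)$ is a domain.

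An irreducible component $Y$ of $W\setminus W^{\sm}$ contains the vertex, and $Y\cap V$ lies in the singular locus of $V$. By Krull's theorem,
\[
\dim Y\leq\dim(Y\cap V)+k\leq\dim V-2+k=\dim W-2 .\qedhere
\]
\end{proof}

\begin{prop}\label{prop: deformation}
Let $W^\circ\subseteq W$ be a big $\bG_m$-invariant open subset that meets $V$, and let $t_1,\dots,t_N\in\bA^1$ be distinct points, $N\geq1$. There are an integer $m>0$ and a dense open subset $O\subseteq\bG_m^k$ with the following property. For $c\in O$ and a general point $(p_1,\dots,p_N)\in W_c^N$, there is a homogeneous map
\[
\Gamma\colon\bA^2\setminus\{0\}\longrightarrow W^\circ\cap W^{\sm}
\]
of degree $m$ such that
\begin{enumerate}[\rm(1)]
\item $x_j\circ\Gamma=c_j\,y_0^{mw_j}$ for $j=1,\dots,k$;
\item $\Gamma(1,t_i)=p_i$ for $i=1,\dots,N$;
\item $(T_x)_\Gamma$ is ample.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\gamma$ as in Proposition~\ref{prop: maps to cone}. After precomposing with $(y_0^N,y_1^N)$, we may assume that all line bundle summands of $(T_V)_\gamma$ have degree at least $N$. Let $m$ be the degree of $\gamma$. Define
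\[
\cY=\bigl\{(p,y,c)\in W^{\sm}\times(\bA^2\setminus\{0\})\times\bA^k\ :\ x_j(p)=c_jy_0^{mw_j}\text{ for all }j\bigr\}\big/\bG_m,
\]
where $\lambda\cdot(p,y,c)=(\lambda^m\cdot p,\lambda y,c)$. The scheme $\cY$ is open in a scheme that is affine and of finite type over $\bP^1\times\bA^k$, so it is quasi-projective. Over each standard chart of $\bP^1$, the projection $\cY\to\bP^1\times\bA^k$ is a base change of $x|_{W^{\sm}}$. Hence this projection is smooth. As schemes over $\bA^k$, the fibers of $\cY\to\bP^1$ are
\begin{equation}\label{eqn: fibers of Y}
\cY_t=W^{\sm}\quad(t\in\bA^1),\qquad\cY_\infty=V_{\reg}\times\bA^k .
\end{equation}

A section of $\cY$ over $\bP^1\times\{c\}$ is the same as a homogeneous map $\Gamma\colon\bA^2\setminus\{0\}\to W^{\sm}$ of degree $m$ satisfying (1). Its normal bundle in the fiber over $c$ is $\cN=(T_x)_\Gamma$. These sections are parametrized by a scheme $\Sigma$ locally of finite type over $\bA^k$, and $\gamma$ is a point of $\Sigma$ over $c=0$. We use the standard deformation theory of sections; see \cite[\S\S II.1 and II.3]{Kol96}. The morphism $\Sigma\to\bA^k$ is smooth at points where $H^1(\bP^1,\cN)=0$. For a finite set $Z\subset\bP^1$, evaluation at $Z$ maps $\Sigma$ to the fiber product over $\bA^k$ of the $\cY_t$ with $t\in Z$. This map is smooth at points where $H^1(\bP^1,\cN(-Z))=0$.

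Replace $\Sigma$ by a smooth irreducible open neighborhood of $\gamma$ on which all summands of $\cN$ have degree at least $N$. Then (3) holds on $\Sigma$, and evaluation at any set of at most $N$ points is smooth.

For each $t\in\bA^1$, the evaluation $\Sigma\to W^{\sm}$ at $t$ is smooth, so the preimage of $W^{\sm}\setminus W^\circ$ has codimension at least two. The closed set
\[
\{(\Gamma,t)\in\Sigma\times\bA^1:\Gamma(1,t)\notin W^\circ\}
\]
therefore has dimension less than $\dim\Sigma$, and it does not dominate $\Sigma$. Evaluation at $\infty$ is smooth, and its target in \eqref{eqn: fibers of Y} is irreducible, so it is dominant. Since $V$ meets $W^\circ$, a general $\Gamma$ satisfies $\Gamma(0,1)\in W^\circ$. We obtain a dense open subset $\Sigma'\subseteq\Sigma$, lying over $\bG_m^k$, whose members have image in $W^\circ$.

Let $O$ be the image of $\Sigma'$ in $\bG_m^k$, which is open. For $c\in O$, evaluation at $t_1,\dots,t_N$ is a smooth morphism from the nonempty scheme $\Sigma'_c$ to $W_c^N$. By Lemma~\ref{lem: fibers}, its image is a dense open subset. This gives (2).
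\end{proof}

The case $k=1$ already has a consequence for affine varieties.

\begin{cor}
Let $A$ be a commutative $\bC$-algebra with an exhaustive multiplicative filtration $\bC=F_0\subseteq F_1\subseteq\cdots$. Suppose that $\on{gr}A$ is a finitely generated normal domain of positive dimension with Gorenstein rational singularities. Then any finite number of general points of $\on{Spec}A$ lie on the image of a morphism $\bA^1\to(\on{Spec}A)_{\reg}$.
\end{cor}

\begin{proof}
Let $W$ be the spectrum of the Rees algebra $\bigoplus_dF_d\,x^d$. Then $W_0=\on{Spec}\on{gr}A$ is klt by (F2), and $W_c\cong\on{Spec}A$ for $c\neq0$. Apply Proposition~\ref{prop: deformation} with $W^\circ=W$, and restrict $\Gamma$ to the line $y_0=1$.
\end{proof}

For example, this applies to the hypersurface $z_1^{a_1}+\dots+z_r^{a_r}=1$ when $r\geq3$ and $\sum1/a_i>1$.

\section{Affine lines on dlt Fano pairs}\label{sec: affine lines}

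\subsection{Statement of the main theorem}
We return to the pair $(X,\Delta)$ and the notation of Section~\ref{sec: main results}. Put $M_{\bC}=M\otimes\bC$. Pairing logarithmic vector fields with the forms $du/u$ defines a homomorphism on $X^\circ$,
\[
\delta\colon T_X(-\log D)\longrightarrow M_{\bC}^\vee\otimes\cO_{X^\circ}.
\]
The following is the precise form of Theorem~\ref{thm: intro albanese}.

\begin{thm}\label{thm: main}
The morphism $\alpha\colon U\to\bG_m^q$ is dominant, and its nonempty fibers are irreducible. The homomorphism $\delta$ is surjective on a big open subset $X^\bullet$ of $X$ contained in $X^\circ$.

Let $\beta$ be a positive class and let $N\geq1$. There is an integer $m>0$ such that $N$ general points on a general fiber of $\alpha$ lie on an $\bA^1$-curve $f\colon\bP^1\to X^\bullet$ with the following properties.
\begin{enumerate}[\rm(1)]
\item For every Weil divisor $L$ on $X$ we have $\deg f^*\cO_X(L)=m\beta(L)$. The contact order of $f$ with $D_j$ at $\infty$ is $m\beta(D_j)$.
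\item The bundle $\cE=\ker(f^*\delta)$ is ample, and $f^*T_X(-\log D)\cong\cO^{\oplus q}\oplus\cE$.
\end{enumerate}
\end{thm}

\subsection{Proof of the main theorem}
Let $W$ be the total coordinate space of Section~\ref{sec: cox}, made into a cone by $\beta$. By Proposition~\ref{prop: central fiber}, the hypotheses of Section~\ref{sec: deformation} hold, and $W^\circ$ meets $V$. The group $H$ acts on $\bA^k$ through the characters $[D_1],\dots,[D_k]$, and $x$ is equivariant. Thus $W^\bullet=W^\circ\cap W^{\sm}$ is $H$-invariant. It is big by Lemma~\ref{lem: fibers}, so it is the preimage of a big open subset $X^\bullet$ of $X$.

We first compare the tangent bundles upstairs and downstairs.

\begin{lemma}\label{lem: tangent}
On $W^\bullet$ there is an $H$-equivariant exact sequence
\[
T_x\xrightarrow{\ d\pi\ }\pi^*T_X(-\log D)\xrightarrow{\ \pi^*\delta\ }M_{\bC}^\vee\otimes\cO\longrightarrow0 .
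\]
\end{lemma}

\begin{proof}
On $W^\bullet$, the divisor $\widehat D$ is the pullback of $D$ under the torsor $\pi$. It is also the pullback of the coordinate hyperplanes under the smooth morphism $x$. We get two exact sequences
\begin{gather*}
0\longrightarrow\on{Lie}(H)\otimes\cO\longrightarrow T_W(-\log\widehat D)\longrightarrow\pi^*T_X(-\log D)\longrightarrow0,\\
0\longrightarrow T_x\longrightarrow T_W(-\log\widehat D)\xrightarrow{\ (dx_j/x_j)_j\ }\cO^{\oplus k}\longrightarrow0 .
\end{gather*}
They identify the cokernel of $T_x\to\pi^*T_X(-\log D)$ with the cokernel of $\on{Lie}(H)\otimes\cO\to\cO^{\oplus k}$. The latter map is constant, and it is dual to $\bC^k\to\Cl(X)\otimes\bC$. By \eqref{eqn: units}, its cokernel is $M_{\bC}^\vee\otimes\cO$.

For $a\in M\subseteq\bZ^k$, the monomial $x^a$ is $H$-invariant. It descends to a unit $u$ on $U$ with divisor $\sum a_jD_j$, and $\pi^*(du/u)=\sum a_j\,dx_j/x_j$. Hence the projection onto the cokernel is $\pi^*\delta$.
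\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Lemma~\ref{lem: tangent} shows that $\delta$ is surjective on $X^\bullet$.

We have $\pi^{-1}(U)=W^\circ\cap x^{-1}(\bG_m^k)$. The quotient of $\bG_m^k$ by the image of $H$ is the torus with character group $M$. Up to a translation of this torus, $\alpha$ is the map induced by $x$ on quotients by $H$. Since $x$ is flat, $\alpha$ is dominant. If $\bar c$ is the image of $c\in\bG_m^k$ in the quotient, then
\begin{equation}\label{eqn: fiber of alpha}
\alpha^{-1}(\bar c)=\pi(W_c\cap W^\circ)
\end{equation}
as sets. By Lemma~\ref{lem: fibers}, this set is irreducible or empty.

Take $\Gamma$ as in Proposition~\ref{prop: deformation}. The composite $\pi\circ\Gamma$ is $\bG_m$-invariant, so it defines a morphism $f\colon\bP^1\to X^\bullet$. By \eqref{eqn: fiber of alpha}, we can make $f$ pass through $N$ general points of a general fiber of $\alpha$.

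A local generator of $\cO_X(L)$ is a nonvanishing function on the torsor of weight $\beta(L)$. It pulls back under $\Gamma$ to a nonvanishing function that is homogeneous of degree $m\beta(L)$. Therefore $f^*\cO_X(L)\cong\cO(m\beta(L))$, and in particular $f$ is nonconstant. The identity $x_j\circ\Gamma=c_jy_0^{mw_j}$, with $c_j\neq0$, says that $f^*D_j=m\beta(D_j)\cdot\infty$. Thus $f$ is an $\bA^1$-curve, and (1) holds.

Pulling back the sequence of Lemma~\ref{lem: tangent} and descending to $\bP^1$, we obtain an exact sequence
\[
(T_x)_\Gamma\longrightarrow f^*T_X(-\log D)\xrightarrow{\ f^*\delta\ }\cO^{\oplus q}\longrightarrow0 .
\]
Hence $\cE$ is a quotient of the ample bundle $(T_x)_\Gamma$, and it is ample. The surjection $f^*\delta$ splits because $H^1(\bP^1,\cE)=0$. This proves (2).
\end{proof}

\subsection{Logarithmic tensors and the connectedness criterion}\label{sec: tensors}

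\begin{proof}[Proof of Theorem~\ref{thm: intro tensors}]
On $X^\bullet$, the dual of $\delta$ embeds $M_{\bC}^{\otimes r}\otimes\cO$ as a subbundle of $\Omega^1_X(\log D)^{\otimes r}$. So the map in the statement is injective.

Let $\theta$ be a section of $\Omega^1_X(\log D)^{\otimes r}$ on $X^\circ$, and let $f$ be a curve as in Theorem~\ref{thm: main}. We have
\[
f^*\Omega^1_X(\log D)\cong(M_{\bC}\otimes\cO)\oplus\cE^\vee .
\]
The quotient of $f^*\Omega^1_X(\log D)^{\otimes r}$ by $M_{\bC}^{\otimes r}\otimes\cO$ is thus a sum of line bundles of negative degree. It has no nonzero sections, so $\theta$ takes values in $M_{\bC}^{\otimes r}$ along $f$. The images of these curves have Zariski dense union in $X$. Hence $\theta|_{X^\bullet}$ is a section of $M_{\bC}^{\otimes r}\otimes\cO$. Its coefficients are regular functions on a big open subset of a normal projective variety, so they are constant.
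\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: intro main}]
Condition (a) means that $q=0$. It is equivalent to (c) by Theorem~\ref{thm: intro tensors}. If $q=0$, then $U$ is the only fiber of $\alpha$, and Theorem~\ref{thm: main} gives a very free $\bA^1$-curve through $N$ general points for every $N$. This proves (b) and the last assertion. Conversely, a unit on $U$ is constant along every morphism $\bA^1\to U$, so (b) implies (a).
\end{proof}

\begin{remark}\label{rem: sharp}
The dlt hypothesis cannot be weakened to lc; compare \cite[\S3]{CLT26}. Let $D\subset\bP^3$ be the cone over a smooth plane cubic $E$. Then $(\bP^3,D)$ is an lc Fano pair, and $U=\bP^3\setminus D$ has only constant units. Projection from the vertex maps $U$ onto $\bP^2\setminus E$. This surface has a nonzero logarithmic $2$-form, so it is not dominated by a family of affine lines. Hence $U$ is not $\bA^1$-connected. The step that fails is Proposition~\ref{prop: central fiber}: here $V$ is the affine cone over $D$, which is not klt.
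\end{remark}

\begin{remark}
Because $\Delta$ may have a fractional part, the theorems cover some pairs that are only weakly log Fano. Let $(X,D)$ be a smooth projective pair with $D$ a reduced simple normal crossings divisor and $L=-(K_X+D)$ nef and big. Suppose that no stratum of $D$ lies in the augmented base locus of $L$. Then $L\sim_{\bQ}A+E$, where $A$ is ample and $E$ is effective and contains no stratum. For small rational $\epsilon>0$, the pair $(X,D+\epsilon E)$ is dlt Fano with $\lfloor D+\epsilon E\rfloor=D$. So Theorems~\ref{thm: intro main}--\ref{thm: intro tensors} hold for $(X,D)$.
\end{remark}

\end{document}
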